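\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,times}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\A{\mathbb A}\def\bP{\mathbb P}
\def\bL{\mathbb L}\def\L{\varLambda}\def\m{\mathfrak m}\def\fo{\mathfrak o}
\def\D{\mathscr D}\def\cE{\mathscr E}\def\cF{\mathscr F}\def\cG{\mathscr G}
\def\cK{\mathscr K}\def\cL{\mathscr L}\def\cO{\mathscr O}
\def\Spec{\operatorname{Spec}}\def\Ext{\operatorname{Ext}}\def\Hom{\operatorname{Hom}}
\def\RHom{R\!\operatorname{Hom}}\def\sHom{\mathscr H\!om}
\def\Tr{\operatorname{Tr}}\def\res{\operatorname{res}}\def\ad{\mathrm{ad}}
\def\lra{\longrightarrow}\def\wh{\widehat}\def\ol{\overline}\def\ssm{\smallsetminus}
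\begin{document}
\title[\'Etale duality over power series rings]{\'Etale duality for constructible sheaves\\ over power series rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Jannsen, Saito and Sato \cite{JSS} proved a duality for constructible \'etale sheaves on any separated scheme of finite type over $\Z$, with no condition on the singularities or on the order of the coefficients. We extend it in two directions. We replace the base $\Z$ by $\Z[[x_1,\dots,x_r]]$, which brings in all complete noetherian local rings with finite residue field. And on quasi-projective arithmetic schemes we determine the dual of cohomology without supports.

Both extensions come from one local theorem on $p$-torsion sheaves over $\Z_p[[x_1,\dots,x_r]][1/p]$, whose proof takes up most of the paper.

\subsection{\'Etale duality}
Write $M^*=\Hom(M,\Q/\Z)$. For $X$ separated of finite type over $\Z$ and $\cL$ constructible, the main theorem of \cite[\S1]{JSS} is an isomorphism
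\begin{equation}\label{jss}
\Ext^{1-m}_X(\cL,\D_X)\cong H^m_c(X,\cL)^*
\end{equation}
of finite groups. Here $\D_X$ is the exceptional inverse image of an explicit complex on $\Spec\Z$, and $H_c$ is modified at the real place. We prove the following.

\smallskip
(i) The isomorphism \eqref{jss} holds for all separated schemes of finite type over $\Z[[x_1,\dots,x_r]]$, with an equally explicit dualizing complex (Theorem \ref{main}). The case $r=0$ is \eqref{jss}. For $r>0$ the groups are in general infinite.

(ii) In particular, for a complete noetherian local ring $(B,\m)$ with finite residue field, of any dimension and characteristic, $\Ext^{1-m}_B(\cL,\D_B)$ is the dual of $H^m_\m(B,\cL)$ for every constructible $\cL$ (Corollary \ref{local}).

\subsection{Cohomology without supports}
Put $D\cL=R\sHom(\cL,\D_X)$. If the order of $\cL$ is not invertible on $X$, then $D\cL$ need not be constructible, and one cannot exchange $\cL$ and $D\cL$ in \eqref{jss}. We supply the missing half of the duality.

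\smallskip
(iii) For $X$ quasi-projective over $\Z$, the dual of $H^m(X,\cL)$, modified at the real place, is a cohomology group of $D\cL$ with compact support, formed with the formal neighbourhood of the boundary (Theorem \ref{formal}, Corollary \ref{open}).

(iv) At each closed point $x$ of an arithmetic scheme, $H^m_x(X,\cL)$ and the cohomology of $D\cL$ on the henselization are in non-degenerate duality (Corollary \ref{hensel}).

\subsection{Earlier work}
Geisser \cite{Ge} obtained \eqref{jss} with Bloch's cycle complex, over bases of dimension at most one. For coefficients prime to the residue characteristic, (ii) follows from Gabber's duality \cite[XVII]{ILO}. For the $p$-part in mixed characteristic, the closest results that we know are in dimension two. Saito \cite{Sa} began the arithmetic duality of two-dimensional local rings, and Suzuki \cite{Su1,Su2} proved a duality for Tate twists on open subsets of the punctured spectrum, allowing any perfect residue field. Kato and Suzuki \cite{KS} proved a duality for $p$-adic nearby cycles of Tate twists on smooth schemes, and asked for an extension to singular schemes and constructible coefficients. Our Theorem \ref{key} is a cohomological form of such an extension for finite residue fields. We do not prove a statement on their relatively perfect site.

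In characteristic $p$, Kerz and Zhao \cite{KZ} treat complete regular local rings. For constant coefficients on smooth varieties over finite fields, dualities of type (iii) are due to Jannsen, Saito and Zhao \cite{JSZ} and to Gupta and Krishna \cite{GK}. Our \S\ref{s2} is a variant of the classical argument with Frobenius and Cartier operators (\cite{Mi}; see also \cite{BR}). The new part is \S\ref{s3}.

Several ideas there are borrowed. In \S\ref{s32} we carry Herr's proof of Tate duality \cite{He} over to relative $(\varphi,\Gamma)$-modules \cite{AI}, with a vanishing lemma modelled on \cite{CC}. The Noether normalization in \S\ref{s33} is a trick of the kind used by Achinger \cite{Ac}. In \S\ref{s35} we combine algebraization by Weierstrass preparation and Elkik's theorem, as in Gabber's work \cite{ILO}, with Deligne's local-global argument \cite{De}. Berkovich \cite{Be} had used duality to compare algebraic and analytic cohomology.

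\subsection{Notations and conventions}
Cohomology is \'etale unless the coefficients are coherent. A \emph{constructible complex} is a bounded complex with constructible torsion cohomology sheaves. Inverse images of a sheaf are often denoted by the same letter. When a prime $p$ is fixed, we put $\L=\F_p$ and $T_p=T\otimes\F_p$ for a scheme $T$. We write $i:T_p\to T$ and $j:T[1/p]\to T$ for the inclusions, and $\Psi=i^*Rj_*$. Derived categories carry their usual enhancements, so that cubical diagrams have total complexes. Signs play no role in our statements.

We often use the following d\'evissage. Suppose two contravariant exact functors take sheaves to complexes with a uniform lower bound. A morphism between them is an isomorphism on a sheaf if it is so on the terms of a left resolution.

\subsection{Facts from \'etale cohomology}
We use the following results. All coefficients are torsion.
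\begin{enumerate}
\item[(E1)] If $(R,I)$ is a henselian pair and $T$ is proper over $R$, then $T$ and $T\otimes R/I$ have the same cohomology (\cite{Ga} and proper base change).
\item[(E2)] Let $R\to R'$ be a map of noetherian rings which induces an isomorphism of $I$-adic completions, and let $\iota$ be the inclusion of $V(I)$. Then $R\iota^!$ is unchanged by pull-back to $R'$. If both pairs are henselian, the complements of $V(I)$ have the same cohomology and, for principal $I$, the same finite \'etale covers (\cite{Fu}, \cite[XX]{ILO}, \cite{El}).
\item[(E3)] On finite-dimensional excellent schemes over $\Z[1/n]$, the six operations preserve constructibility for $\Z/n$-coefficients, and absolute purity holds. On regular ones $\Z/n$ is dualizing \cite[XIII, XVI, XVII]{ILO}. The functors $Rf_*$ and $R\sHom(\cF,-)$, for $\cF$ constructible, commute with regular base change, by \cite{Po} and smooth base change. Adic completions of finitely generated rings are excellent \cite{Va}.
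\item[(E4)] If $R$ is excellent henselian local, with residue field algebraic over $\F_p$, then open subschemes of $\Spec R$ have finite $p$-cohomological dimension (by \cite{GO}).
\item[(E5)] Let $Y$ be of finite type over a $p$-adically complete noetherian ring. Let $Y^{\rm rig}$ be the adic generic fibre of its $p$-adic completion, and $\mu:Y^{\rm rig}_{\text{\'et}}\to Y[1/p]_{\text{\'et}}$ the natural morphism. For $C\subset Y_p$ closed,
\[R\Gamma_{{\rm sp}^{-1}C}(Y^{\rm rig},\mu^*\cF)=R\Gamma_C(Y_p,\Psi\cF)\]
\cite[3.5.13]{Hu}. For $Y$ proper, (E1) then gives $R\Gamma(Y^{\rm rig},\mu^*\cF)=R\Gamma(Y[1/p],\cF)$.
\end{enumerate}

We also note that \eqref{jss} holds for all bounded complexes $\cL$ with torsion cohomology. Indeed, a torsion sheaf is a filtered colimit of constructible ones, $H_c$ commutes with such colimits, and inverse systems of finite groups have no higher limits.

\section{Duality over power series rings}

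\subsection{Dualizing complex}
Let $T$ be a regular noetherian scheme, flat over $\Z$, all of whose fibres $T_p$ are regular. Locally $T$ is a limit of smooth $\Z$-schemes \cite{Po}. Fix $d\ge1$. By \cite[Theorem 1.4]{BK} there is a residue map
\[R^dj_*\mu_{p^n}^{\otimes d}\lra i_*W_n\Omega^{d-1}_{T_p,\log}.\]
It kills symbols of units and sends $\{p,a_1,\dots,a_{d-1}\}$ to $d\log\bar a_1\cdots d\log\bar a_{d-1}$.

\begin{defn}
Put $\D_T=\bigoplus_p\D_{T,p}$, where $\D_{T,p}[-2d]$ is the mapping fibre of the residue map
\[\tau_{\le d}Rj_*\Q_p/\Z_p(d)\lra i_*W_\infty\Omega^{d-1}_{T_p,\log}[-d].\]
\end{defn}

Up to shift, this is the Tate twist of Schneider and Sato \cite{St}. For fixed $d$ it is contravariant in $T$ and compatible with filtered colimits of rings. If $T$ is smooth over $\Z$ of dimension $d$, it is the dualizing complex of Jannsen, Saito and Sato, by \cite[\S0.2\,(ii)--(iv)]{JSS}.

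Suppose that $T_p$ has locally a $p$-basis with $d-1$ elements. Then the truncation is superfluous by \cite[1.4.1]{BK}, so that
\begin{equation}\label{pieces}
j^*\D_{T,p}=\Q_p/\Z_p(d)[2d],\qquad Ri^!\D_{T,p}=W_\infty\Omega^{d-1}_{T_p,\log}[d-1].
\end{equation}
When computing $\Ext$ from $\L$-sheaves, we may work over $\L$ and replace these by $\mu_p^{\otimes d}[2d]$ and $\nu[d-1]$. Here $\nu$ is defined by the exact sequence
\begin{equation}\label{cartier}
0\lra\nu\lra\omega\xrightarrow{1-C}\omega\lra0,\qquad\omega=\Omega^{d-1}_{T_p},
\end{equation}
with $C$ the Cartier operator.

\begin{lem}\label{inv}
Let $W$ be affine and smooth over $\Z$, of dimension $d$. Let $\iota:Z\to W$ be a closed immersion, and $\wh W$ the spectrum of the completion of $\cO(W)$ along $Z$. Then $\D_Z=R\iota^!\D_W\to R\iota^!\D_{\wh W}$ is an isomorphism.
\end{lem}
\begin{proof}
For the $p$-component, it suffices to check this after $j^*$ and after $Ri^!$. The first case is (E2). By \eqref{pieces} and \eqref{cartier}, the second reduces to the invariance of the local cohomology of $\omega$ under completion.
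\end{proof}

\subsection{Higher-dimensional duality}
Let $S=\Spec\Z[[x_1,\dots,x_r]]$ and $d=r+1$, and let $\iota:\Spec\Z\to S$ be the zero section. Lemma \ref{inv} gives $R\iota^!\D_S=\D_\Z$. For $f:X\to S$ separated of finite type, put
\[\D_X=Rf^!\D_S,\qquad H^m_c(X,\cL)=H^m_c(\Spec\Z,R\iota^!Rf_!\cL).\]
Adjunction gives a trace map $H^1_c(X,\D_X)\to H^1_c(\Spec\Z,\D_\Z)=\Q/\Z$.

\begin{thm}\label{main}
For every constructible complex $\cL$ on $X$ and every $m$, the Yoneda pairing and the trace map induce an isomorphism
\[\Ext^{1-m}_X(\cL,\D_X)\cong H^m_c(X,\cL)^*.\]
\end{thm}

Let $(B,\m)$ be a complete noetherian local ring with finite residue field. Sending the $x_a$ to generators of $\m$ makes $\Spec B$ finite over $S$.

\begin{cor}\label{local}
For $f:X\to\Spec B$ separated of finite type and $\cL$ constructible,
\[\Ext^{1-m}_X(\cL,\D_X)\cong H^m_\m(B,Rf_!\cL)^*.\]
In particular, let $B$ be a domain of dimension $b$, and $u:U\to\Spec B$ a regular open subscheme on which $n$ is invertible. For every locally constant constructible $\Z/n$-sheaf $\bL$ on $U$,
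\[H^{2b+1-m}(U,\bL^\vee(b))\cong H^m_\m(B,u_!\bL)^*.\]
\end{cor}
\begin{proof}
The first formula is a case of the theorem. The second follows from it by absolute purity.
\end{proof}

\subsection{Duality along a closed subscheme}\label{s13}
Let $Y$ be a separated noetherian scheme and $Z\subset Y$ closed. Choose a finite affine open covering of $Y$, with intersections $W_J$, and let $\wh W_J$ be the spectrum of the completion of $\cO(W_J)$ along $Z$. For a contravariant functor $\Phi$ with values in complexes, let $\Phi(\wh Y_Z)$ be the total complex of the \v Cech diagram $J\mapsto\Phi(\wh W_J)$.

Take $P=\bP^r_\Z$, $d=r+1$, and a closed immersion $\iota:Z\to P$. By (E2) and Lemma \ref{inv}, applying $R\iota^!$ on each $\wh W_J$ gives a morphism
\[\beta:\RHom_{\wh P_Z}(\cL,\D)\lra\RHom_Z(R\iota^!\cL,\D_Z).\]

\begin{thm}\label{formal}
For every constructible complex $\cL$ on $P$, the morphism $\beta$ is an isomorphism. Hence
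\[\Ext^{1-m}_{\wh P_Z}(\cL,\D)\cong H^m_c(Z,R\iota^!\cL)^*.\]
\end{thm}

In particular the source does not depend on the covering. Now let $f:X\to\Spec\Z$ be quasi-projective. Choose an immersion $u:X\to P$ and put $Z=\ol X\ssm X$. For $\cL$ constructible on $X$, let $\wh H^*_c(X,D\cL)$ be the cohomology of the mapping fibre of
\[R\Gamma(X,D\cL)=\RHom_P(u_!\cL,\D_P)\lra\RHom_{\wh P_Z}(u_!\cL,\D).\]
With henselizations in place of completions, this would be $H^*(P,u_!D\cL)$.

\begin{cor}\label{open}
There is a canonical isomorphism
\[\wh H^{1-m}_c(X,D\cL)\cong H^m_c(\Spec\Z,Rf_*\cL)^*.\]
The right side is $H^m(X,\cL)^*$ if $X(\mathbb R)=\emptyset$ or if $\cL$ has odd order.
\end{cor}
\begin{proof}
By Theorem \ref{formal} and the triangle $\iota_*R\iota^!u_!\cL\to u_!\cL\to Ru_*\cL$, the mapping fibre is $\RHom_P(Ru_*\cL,\D_P)$. Apply \eqref{jss} on $P$.
\end{proof}

Quasi-projectivity is used to define $\D$ on the formal neighbourhood, and we do not remove it. The next statement does not need it.

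\begin{cor}\label{hensel}
Let $X$ be separated of finite type over $\Z$, let $x$ be a closed point with henselization $X^h_x$, and let $\cL$ be constructible on $X$. Then the pairing
\[H^m_x(X,\cL)\times\Ext^{1-m}_{X^h_x}(\cL,\D_X)\lra\Q/\Z\]
is non-degenerate on both sides.
\end{cor}

Without completion the second group need not be the full dual of the first. For $X=\A^1_{\F_p}$, $\cL=\L$ and $m=2$, both groups are countably infinite. The two theorems and Corollary \ref{hensel} are proved in \S\ref{s4}.

\section{The case of $p$-torsion in characteristic $p$}\label{s2}

\subsection{Statement}
We treat two cases together. In the local case, $Y=\Spec\F_p[[x_1,\dots,x_r]]$ and $Z$ is the closed point. In the projective case, $Y=\bP^r_{\F_p}$ and $Z$ is any closed subscheme. The trace maps of \S1 identify $H^{r+1}_Z(Y,\nu)$, resp.\ $H^{r+1}(Y,\nu)$, with $\L$.

By \eqref{cartier}, this group is the cokernel of $1-C$ on $H^r_Z(Y,\omega)$, resp.\ $H^r(Y,\omega)$. The residue map is non-zero and $C$-invariant, so the trace is a non-zero multiple of the residue.

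\begin{prop}\label{charp}
For every constructible $\L$-sheaf $\cG$ on $Y$, the trace induces an isomorphism $\Ext^{r+1-m}_{\wh Y_Z,\L}(\cG,\nu)\cong H^m_Z(Y,\cG)^*$.
\end{prop}

\subsection{Proof of Proposition \ref{charp}}
Consider \'etale maps $u:U\to Y$ with $U=\ol U\ssm\Delta$ affine, where $h:\ol U\to Y$ is finite flat, $\ol U$ is integral and $\Delta$ is an effective Cartier divisor. These generate the \'etale topology. Indeed, an \'etale map is locally given by an irreducible monic polynomial, and after rescaling the variable this defines a finite flat $\ol U$ in the total space of a line bundle on $Y$. So by d\'evissage we may assume $\cG=u_!\L$.

Put $\cE_k=h_*\cO(-k\Delta)$ and $\cE'_k=\sHom(\cE_k,\omega)$. These are vector bundles, and the trace form gives $\bigcup_k\cE'_k=u_*\omega_U$. Let $\varphi$ be the $p$-th power map. The Cartier operator of $\omega_U$ is given by $(C\lambda)(e)=C(\lambda(\varphi e))$. It maps $\cE'_{pk}$ into $\cE'_k$, so it is locally nilpotent on $u_*\omega_U/\cE'_1$. Therefore
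\[\cG\simeq[\cE_1\xrightarrow{1-\varphi}\cE_1],\qquad R\sHom(\cG,\nu)=Ru_*\nu\simeq[\cE'_1\xrightarrow{1-C}\cE'_1].\]
The same holds after base change to each $\wh W_J$, which has the same local $p$-bases as $Y$.

We have the identity
\[(1-C)(\lambda(e))=((1-C)\lambda)(e)-C\bigl(\lambda((1-\varphi)e)\bigr).\]
It defines a pairing of the two complexes into $[\omega\xrightarrow{1-C}\omega]$. On the subsheaf $\cG\subset\cE_1$ this is the evaluation pairing, so it represents the Yoneda pairing. Its components of total degree one are $\lambda(e)$ and $-C(\lambda(e))$.

As the residue is $C$-invariant, both components induce, up to a non-zero scalar, the map
\[H^q(\wh Y_Z,\cE'_1)\lra H^{r-q}_Z(Y,\cE_1)^*\]
of coherent duality. This map is bijective, by local duality in the local case and by formal duality \cite[III.3.3]{Ha} in the projective case. The five lemma finishes the proof.\qed

\section{The case of $p$-torsion in mixed characteristic $(0,p)$}\label{s3}

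In this section all sheaves are $\L$-sheaves. We put
\[\fo=\Z_p[\zeta_{p^2}],\qquad A=\fo[[x_1,\dots,x_r]],\qquad X=\Spec A[1/p],\qquad d=r+1,\]
and we use $\zeta_p$ to trivialize Tate twists.

\subsection{Statement}
For a complete noetherian local $\Z_p$-algebra $(B,\m)$ with finite residue field and a complex $\cF$ on $\Spec B[1/p]$, put
\[Q_B(\cF)=R\Gamma_\m(\Spec B/p,\Psi\cF)=R\Gamma_\m(\Spec B,j_!\cF)[1].\]
This is compatible with finite direct images. A closed point $v$ of $\Spec B[1/p]$ is the spectrum of a $p$-adic field, and $Q_B(v_*\cG)=R\Gamma(v,\cG)$.

Suppose that $B$ is an $\fo$-algebra and that $B[1/p]$ is regular of pure dimension $n-1$. Then purity and the invariant map give
\[H^{2n}_v(B[1/p],\L)=H^2(v,\L)=\L.\]
The image of $1$ is a \emph{point class} $[v]\in H^{2n}Q_B(\L)$. Corestriction is bijective on $H^2$ of $p$-adic fields. Hence the trace map of a smooth morphism sends point classes to point classes.

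\begin{thm}\label{key}
There is an isomorphism $\tau_A:H^{2d}Q_A(\L)\cong\L$. For every constructible complex $\cF$ on $X$, it induces an isomorphism
\[\RHom_X(\cF,\L)[2d]\cong Q_A(\cF)^*.\]
\end{thm}

Since $\tau_A$ is unique up to a scalar, the statement does not depend on the coordinates of $A$.

\subsection{Locally constant sheaves}\label{s32}
\begin{prop}\label{lisse}
There is a linear form $\tau_A$ on $H^{2d}Q_A(\L)$ which induces isomorphisms $H^q(X,\bL^\vee)\cong H^{2d-q}Q_A(\bL)^*$ for all $q$ and all locally constant constructible $\bL$. In particular $\tau_A$ is bijective.
\end{prop}

\begin{proof}
\emph{Step 1: $(\varphi,\Gamma)$-modules.} For $I\subset\{1,\dots,r\}$, let $A_I$ be the $p$-adic completion of $A[1/\prod_{a\in I}x_a]$, and put $\bar A_I=\F_p[[x]][1/\prod_{a\in I}x_a]$. By (E1) and (E2), $Q_A(\bL)$ is the total complex of the cube $I\mapsto R\Gamma(A_I[1/p],\bL)$.

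Put $T_a=1+x_a$. Adjoining all $p$-power roots of $1,T_1,\dots,T_r$ gives a Galois tower over $A_I[1/p]$ with group
\[\Gamma=\Z_p^r\rtimes(1+p^2\Z_p).\]
The $T_a$ form a $p$-basis of $\bar A_I$. Hence the completed union of the tower is perfectoid, and its tilt is the completed perfection of $E_I=\bar A_I[[\pi]]$, with $\pi$ inverted. Here $T_0=1+\pi$ is a compatible system of roots of unity. Expansion in the $p$-basis shows that $\Gamma$ preserves $E_I$. It acts trivially on $E_I/\pi$, and
\[\gamma T_0=T_0^{\chi(\gamma)},\qquad\gamma T_a=T_0^{c_a(\gamma)}T_a\quad(1\le a\le r),\]
where $c_a$ and $\chi$ are the coordinates on $\Gamma$. Put $E=E_\emptyset$ and $F=E[1/\pi]$.

By tilting \cite{Sc1}, $\bL$ gives a local system on $\Spec F$. By \cite[4.1.1]{Ka} this corresponds to a finite projective $F$-module $M$ with a Frobenius-semilinear map $\varphi$ whose linearization is bijective. The group $\Gamma$ acts continuously and semilinearly on $M$, commuting with $\varphi$. The construction respects tensor products and duals. Choose a finitely generated $\Gamma$-stable $E$-submodule $M^+$ which spans $M$. After multiplying it by a power of $\pi$, we have $\varphi M^+\subset\pi M^+$.

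For a topological $\Gamma$-module $N$ with an endomorphism $\phi$, let $C_\phi(N)$ be the complex of continuous cochains of $\Gamma$ with values in $[N\xrightarrow{\phi-1}N]$. Then
\begin{equation}\label{herr}
R\Gamma(A_I[1/p],\bL)=C_\varphi(M\otimes_EE_I),
\end{equation}
naturally in $I$ and compatibly with products (cf.\ \cite{AI}). We recall why. By (E5), the Artin--Schreier sequence on the pro-\'etale site, and acyclicity on affinoid perfectoids \cite[\S4]{Sc2}, the formula holds with $E_I$ replaced by its completed perfection. Divide both modules by the submodules generated by $M^+$, on which $\varphi-1$ is a homeomorphism. The resulting map of discrete modules is injective, and $\varphi$ is locally nilpotent on its cokernel. This gives \eqref{herr}.

The cube $(\bar A_I)$ has cohomology only in degree $r$, where it is $H=H^r_{(x)}(\F_p[[x]])$. Passing to Laurent series in $\pi$ and tensoring with $M$ gives a strictly exact sequence of Banach spaces over $\F_p((\pi))$. Hence
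\[Q_A(\bL)=C_\varphi(N)[-r],\qquad N=M\otimes_FH((\pi)).\]

\emph{Step 2: residues.} The quotient $H((\pi))/H[[\pi]]$ is the top local cohomology module of $E=\F_p[[\pi,x]]$. Put $\eta=d\log T_0\wedge\dots\wedge d\log T_r$, and let $\res:H((\pi))\to\L$ send $h$ to the residue of $h\eta$. The form $\eta$ is $\Gamma$-invariant, because $\chi\equiv1\bmod p$. So $\res$ is $\Gamma$-invariant. By Matlis duality, $\langle m,n\rangle=\res(mn)$ identifies $M^\vee$ with the continuous dual of $N$.

Write $T^b=T_0^{b_0}\cdots T_r^{b_r}$. Every element of $M^\vee$ is uniquely a sum $\sum T^b\varphi(m_b)$ over $b\in[0,p)^d$. Let $\psi$ send it to $m_0$. On $F$ we have $C(a\eta)=\psi(a)\eta$, and residues are $C$-invariant. Therefore
\begin{equation}\label{adj}
\langle m,\varphi n\rangle=\langle\psi m,n\rangle,\qquad\res\circ\,\varphi=\res.
\end{equation}
In particular $\psi$ commutes with $\Gamma$.

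The group $\Gamma$ is a torsion-free $p$-adic analytic pro-$p$ group of dimension $d$, hence a Poincar\'e group \cite{La}. We define $\tau_A$ as the map
\[H^{2d}Q_A(\L)=H^{d+1}C_\varphi(H((\pi)))\xrightarrow{\res}H^d(\Gamma,\L)\cong\L.\]

\emph{Step 3: duality.} The product of the two-term complexes for $M^\vee$ and $N$ is $mn$ in bidegrees $(0,0)$ and $(0,1)$, and $m\varphi(n)$ in bidegree $(1,0)$. By \eqref{adj}, our pairing therefore factors through
\[(1,-\psi):C_\varphi(M^\vee)\lra C_\psi(M^\vee).\]
This map is surjective, and its kernel is acyclic by Lemma \ref{psi} below.

Let $N^+\subset N$ be the image of $M^+\otimes H[[\pi]]$. It is open and bounded, and $\varphi^sN^+\subset\pi^sN^+$. So $C_\varphi(N)\simeq C_\varphi(N/N^+)$. The annihilator $L\subset M^\vee$ of $N^+$ is open, bounded and $\psi$-stable, and it is the full dual of the discrete module $N/N^+$. By \eqref{adj}, $\psi$ is locally nilpotent on $M^\vee/L$. So $C_\psi(L)\simeq C_\psi(M^\vee)$.

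It remains to see that
\[H^q(\Gamma,L)\lra H^{d-q}(\Gamma,N/N^+)^*\]
is bijective. This is Poincar\'e duality for $\Gamma$. Note that a finite free resolution of $\L$ over $\L[[\Gamma]]$ computes the cohomology of $L$ for both its $\pi$-adic and its profinite topology.
\end{proof}

\begin{lem}\label{psi}
For $M$ as in Step 1, the continuous cohomology of $\Gamma$ in $M^{\psi=0}$ vanishes.
\end{lem}
\begin{proof}
For $n\ge2$, let $\Gamma_n$ be the open normal subgroup on which $c_a\equiv0$ and $\chi\equiv1\bmod p^n$. It is uniform. By continuity on generators of $M^+$ and the formulas for the action on $E$, we may choose $n$ such that
\[(\gamma-1)\pi^sM^+\subset\pi^{s+2}M^+\qquad(\gamma\in\Gamma_n,\ s\in\Z).\]
It suffices to prove the vanishing for $\Gamma_n$.

The module $M^{\psi=0}$ is the topological direct sum of the $T^b\varphi^n(M)$ with $b\in[0,p^n)^d$ and $b\not\equiv0\bmod p$. Define $c(\gamma)$ by $p^nc(\gamma)=b_0(\chi(\gamma)-1)+\sum b_ac_a(\gamma)$. Then
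\[\gamma(T^b\varphi^nm)=T^b\varphi^n(T_0^{c(\gamma)}\gamma m)\qquad(\gamma\in\Gamma_n).\]
So the summand is $M$ with a twisted action. For this action, $\gamma-1$ raises the $\pi$-adic filtration by one, and acts on $\operatorname{gr}M$ as multiplication by $c(\gamma)\pi$. Moreover $c\bmod p$ is a non-zero homomorphism $\Gamma_n\to\L$.

Filter $\L[[\Gamma_n]]$ by the powers of its maximal ideal. The graded ring is a polynomial ring in $d$ variables \cite[7.24]{DDMS}, and we have just seen that one variable acts invertibly on $\operatorname{gr}M$. Lift the Koszul resolution of $\L$ to a filtered free resolution over $\L[[\Gamma_n]]$. Its maps into $M$ form a complex with a complete exhaustive filtration and acyclic graded complex. So this complex is acyclic.
\end{proof}

\subsection{Rings with smooth generic fibre}\label{s33}
\begin{lem}\label{point}
For every closed point $v\in X$ we have $\tau_A[v]\ne0$.
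\end{lem}
\begin{proof}
Let $\fo'$ be the ring of integers of $\kappa(v)$ and put $A'=\fo'[[x]]$. Then $g:\Spec A'[1/p]\to X$ is a connected finite \'etale cover with a rational point $v'$ over $v$. By Proposition \ref{lisse} for $g_*\L$, the form $\tau_A\circ\Tr_g$ on $H^{2d}Q_{A'}(\L)$ is bijective. So it suffices to show $[v']\ne0$.

The ring $A'$ is a completed local ring of $\bP^r_{\fo'}$. By (E2) and (E1), forgetting supports gives a map $Q_{A'}(\L)\to R\Gamma(\bP^r_{\kappa(v)},\L)$. It sends $[v']$ to the Gysin image of a generator of $H^2(v',\L)$. This image is non-zero because $v'$ is a rational point.
\end{proof}

\begin{prop}\label{smooth}
Let $B$ be a complete noetherian local ring with finite residue field, flat over $\fo$. Assume that $B[1/p]$ is regular of pure dimension $n-1$, and that the module $\wh\Omega_{B/\fo}[1/p]$ of continuous differentials is generated by $n-1$ exact forms $dt_a$. Let $\tau$ be a linear form on $H^{2n}Q_B(\L)$ which is non-zero on every point class. Then $\tau$ induces isomorphisms
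\[H^q(B[1/p],\L)\cong H^{2n-q}Q_B(\L)^*.\]
\end{prop}
\begin{proof}
We may assume $t_a\in B$. Let $y_1,\dots,y_{n-1}\in B$ lift a system of parameters of $B/p$, and put
\[z_a=y_a^{p^k}+pt_a.\]
Then $B$ is finite over $A_0=\fo[[z_1,\dots,z_{n-1}]]$. Let $\Omega'$ be the $B$-span of the $dt_a$ in $\wh\Omega_{B/\fo}[1/p]$. For large $k$ we have $p^{-1}dz_a\equiv dt_a\bmod p\Omega'$, so the $p^{-1}dz_a$ generate $\Omega'$ by Nakayama's lemma. Thus $g:\Spec B[1/p]\to\Spec A_0[1/p]$ is unramified. Both schemes are regular, and all their closed points have codimension $n-1$, so $g$ is finite \'etale.

By Proposition \ref{lisse} for $g_*\L$, the conclusion holds for $\tau_0=\tau_{A_0}\circ\Tr_g$. The case $q=0$ shows that $\tau=\tau_0(c\cup-)$ for some $c\in H^0(B[1/p],\L)$. Since $\tau[v]=c(v)\tau_0[v]$, the function $c$ vanishes nowhere. So the conclusion holds for $\tau$.
\end{proof}

\subsection{Analytic duality}\label{s34}
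Give $A$ the $p$-adic topology. For $V$ of finite type over $X$, let $V^\ad$ be the associated adic space over $X^\ad=\operatorname{Spa}(A[1/p],A)$, with its morphism of \'etale sites $\mu:V^\ad\to V$.

Let $V$ be affine and \'etale over $\A^e_X$, with structure map $f:V\to X$, and put $n=d+e$. Put $Q_V(\cF)=Q_A(Rf_!\cF)$. Let $\tau_V$ be the linear form on $H^{2n}Q_V(\L)$ obtained from $\tau_A$ and the trace $Rf_!\L[2e]\to\L$.

Choose generators $y_1,\dots,y_k$ of $\cO(V)$ over $A[1/p]$. Define subsets of $V^\ad$ by
\[U_m=\{|p^my_b|\le1\text{ for all }b\},\qquad C_m=\{|p^my_b|<1\text{ for all }b\},\]
and put $Z_m=C_m\cap Z$, where $Z$ denotes the locus $\{|x_a|<1\text{ for all }a\}$. We claim that
\begin{equation}\label{exh}
Q_V(\cF)=\varinjlim_mR\Gamma_{Z_m}(V^\ad,\mu^*\cF).
\end{equation}

Let $u:V\to\ol V$ be a projective compactification over $X$. By (E5) and proper base change, $Q_V(\cF)=R\Gamma_Z(\ol V{}^\ad,u_!\mu^*\cF)$. The complements of the $C_m$ in $\ol V{}^\ad$ are quasi-compact open subsets. Their intersection is the boundary, on which $u_!\mu^*\cF$ vanishes. So \eqref{exh} follows from the continuity of cohomology \cite[\S2.4]{Hu}.

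By \eqref{exh}, the form $\tau_V$ defines a morphism
\[\theta_V(\cF):\RHom_{V^\ad}(\mu^*\cF,\L)[2n]\lra Q_V(\cF)^*.\]
Its composite with the natural map from $\RHom_V(\cF,\L)[2n]$ is the algebraic pairing.

\begin{prop}\label{analytic}
$\theta_V(\cF)$ is an isomorphism for every constructible $\cF$.
\end{prop}
\begin{proof}
For $h:V'\to V$ affine \'etale we have $\theta_V(h_!\L)=\theta_{V'}(\L)$, as one sees from a compactification of $V'$ finite over $\ol V$. By (E4) and d\'evissage, we may therefore assume $\cF=\L$. Then $\theta_V$ is the homotopy limit of the maps
\[\theta_m:R\Gamma(U_m,\L)[2n]\lra R\Gamma_{Z_m}(U_m,\L)^*.\]
It suffices to show that they give isomorphisms of pro-systems of cohomology groups.

Let $R_m=A[p^my_1,\dots,p^my_k]\subset\cO(V)$. Then $U_m=(\Spec R_m)^{\rm rig}$, and $Z_m$ is the preimage under specialization of the zero locus of $(\m_A,p^my)$. This locus is a closed point or is empty. Let $B_m$ be the completion of $R_m$ there, and put $\mathcal B_m=(\Spec B_m)^{\rm rig}$, still for the $p$-adic topology. By (E5) and (E2), pull-back along $\mathcal B_m\to U_m$ gives
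\[R\Gamma_{Z_m}(U_m,\L)=Q_{B_m}(\L).\]

If $B_m\ne0$, it satisfies the hypotheses of Proposition \ref{smooth}. Indeed, by excellence it is equidimensional of dimension $n$ and $B_m[1/p]$ is regular. Its differentials are generated, after inverting $p$, by those of the $x_a$ and of the $e$ \'etale coordinates. The closed points of $\Spec B_m[1/p]$ are closed points of $V$, and the identifications above are functorial in the coefficient sheaf. So $\tau_V$ is non-zero on their classes, by Lemma \ref{point}. Hence $\theta_m$ factors as
\[H^q(U_m,\L)\lra H^q(\mathcal B_m,\L)\xrightarrow{\ \sim\ }H^{2n-q}_{Z_m}(U_m,\L)^*.\]

The ring $B_{m+1}$ is also the completion of $R_{m+1}$ along $(p,p^{m+1}y)$, and this ideal generates $pR_m$ in $R_m$. So $\mathcal B_{m+1}\to U_{m+1}$ is an isomorphism over $U_m$. We may thus compute the map $H^*_{Z_m}\to H^*_{Z_{m+1}}$ on $\mathcal B_{m+1}$. It follows that its dual is the composite
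\[H^q(\mathcal B_{m+1},\L)\lra H^q(U_m,\L)\xrightarrow{\theta_m}H^{2n-q}_{Z_m}(U_m,\L)^*.\]
The maps $H^q(\mathcal B_{m+1},\L)\to H^q(U_m,\L)$ therefore give an inverse to $(\theta_m)$ on pro-systems.
\end{proof}

\subsection{Induction step}\label{s35}
We prove Theorem \ref{key} by induction on $r$. For $\cF$ constructible on $V$ as above, put $\cF^\vee=R\sHom(\cF,\L)$ and
\[\delta_V(\cF)=\operatorname{Cone}\bigl(\mu^*\cF^\vee\to R\sHom(\mu^*\cF,\L)\bigr).\]
This complex vanishes where $\cF$ is locally constant. By (E5) and Proposition \ref{analytic} for $V=X$, the theorem holds for $\cF$ if and only if
\begin{equation}\label{goal}
R\Gamma(X^\ad,\delta_X(\cF))=0.
\end{equation}
This is clear for $r=0$. Let $r>0$. We may assume that $\cF$ is a sheaf.

\smallskip
\emph{Algebraization.} The sheaf $\cF$ is locally constant outside $G=V(g)\subset X$ for some $g\in A$ which is non-zero modulo the uniformizer of $\fo$. After a change of coordinates and Weierstrass preparation, $g$ is a distinguished polynomial in $x_r$ over $A_0=\fo[[x_1,\dots,x_{r-1}]]$. Put $X_0=\Spec A_0[1/p]$.

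By Weierstrass division, $A_0[x_r]/g^k=A/g^k$ for all $k$. So $G$ is finite over $X_0$, and the regular morphism $X\to\A^1_{X_0}$ induces an isomorphism of completions along $G$. For the same reason, $X^\ad\to(\A^1_{X_0})^\ad$ is an isomorphism over the open neighbourhood $\{|g|\le|p|\}$ of $G^\ad$. Indeed, $g$ is nilpotent modulo each power of $p$ in the rings of definition of these two affinoids.

Consider the henselizations of $X$ and of $\A^1_{X_0}$ along $G$. On either one, a constructible sheaf which is locally constant outside $G$ consists of three data: a local system $\bL$ on the complement, a constructible sheaf on $G$, and a map from the latter to the restriction to $G$ of the direct image of $\bL$. By (E2) and regular base change, these data are the same on the two henselizations. Passing to a finite level, we obtain:
\begin{itemize}
\item an affine \'etale neighbourhood $V\to\A^1_{X_0}$ of $G$, and a constructible sheaf $\cF'$ on $V$ which is locally constant outside $G$;
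\item an \'etale neighbourhood $X_1\to X$ of $G$, a map $X_1\to V$ over $\A^1_{X_0}$, and an isomorphism $\cF|_{X_1}\cong\cF'|_{X_1}$.
\end{itemize}
The maps from $X_1$ to $X$ and to $V$ are regular, so they commute with $(-)^\vee$. The induced maps of adic spaces are \'etale near $G^\ad$ and are isomorphisms on $G^\ad$, so near $G^\ad$ they commute with the analytic $R\sHom$. Hence
\begin{equation}\label{same}
\delta_X(\cF)|_{G^\ad}\cong\delta_V(\cF')|_{G^\ad}.
\end{equation}

\smallskip
\emph{Globalization.} Let $f:V\to X_0$ be the structure map, so that $Rf^!\L=\L[2]$. By induction, applied to $Rf_!\cF'$, the composite
\[\RHom_V(\cF',\L)\lra\RHom_{V^\ad}(\mu^*\cF',\L)\lra Q_V(\cF')^*[-2d]\]
is an isomorphism. The second arrow is an isomorphism by Proposition \ref{analytic} over $A_0$, with $e=1$. Hence so is the first.

Let $u:V\to\ol V$ be a projective compactification over $X_0$, and put
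\[\cK=\operatorname{Cone}\bigl(\mu^*Ru_*\cF'^\vee\to Ru_*R\sHom(\mu^*\cF',\L)\bigr).\]
By (E5), what we have just proved says that $R\Gamma(\ol V{}^\ad,\cK)=0$. The complex $\cK$ restricts to $\delta_V(\cF')$ on $V^\ad$. So it is supported on $G^\ad\cup(\ol V\ssm V)^\ad$. Since $G$ is finite over $X_0$, it is closed in $\ol V$, and these two closed sets are disjoint. Therefore $R\Gamma(G^\ad,\delta_V(\cF'))$ is a direct summand of $R\Gamma(\ol V{}^\ad,\cK)$, and vanishes.

As $\delta_X(\cF)$ is supported on $G^\ad$, \eqref{same} now gives \eqref{goal}. This proves Theorem \ref{key}.\qed

\section{Proof of the duality theorems}\label{s4}

\subsection{Proof of Theorem \ref{main}}
By adjunction we may assume $X=S$. The complex $R\iota^!\cL$ is bounded by (E3) and (E4). By \eqref{jss} for $\Spec\Z$, we must show that
\[\RHom_S(\cL,\D_S)\lra\RHom_\Z(R\iota^!\cL,\D_\Z)\]
is an isomorphism. We may assume that $\cL$ is a $\L$-sheaf for some prime $p$, of the form $i_*\cG$ or $j_!\cF$. The first case is Proposition \ref{charp}, by \eqref{pieces}.

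Let $\cL=j_!\cF$ and $\cK=R\iota^!\cL$. By (E1), our map is obtained by taking global sections of
\[\alpha:\iota^*R\sHom(\cL,\D_S)\lra R\sHom(\cK,\D_\Z).\]
Over $\Z[1/p]$ the complex $\cK$ is constructible and $\alpha$ is an isomorphism, by the finiteness and biduality in (E3). So it suffices to show that $R\Gamma(H,\alpha)$ is an isomorphism, where $H$ is the henselization of $\Spec\Z$ at $p$.

Put $B=\Z_p[[x_1,\dots,x_r]]$. The henselization of $S$ at $(p,x)$ has $p$-adic completion $B$. So by (E2) and regular base change, the source of $R\Gamma(H,\alpha)$ is
\[\RHom_{B[1/p]}(\cF,\mu_p^{\otimes d})[2d].\]
The trace identifies the target with
\[R\Gamma_{(p)}(H,\cK)^*[-1]=Q_B(\cF)^*.\]
Indeed, for $j_!j^*\cK$ in place of $\cK$ this is Tate's local duality, and for $i_*i^*\cK$ it is duality over $\F_p$.

The resulting map is the pairing defined by a linear form $t$ on $H^{2d}Q_B(\mu_p^{\otimes d})$. On classes supported at the origin of $\Spec B[1/p]$, the form $t$ is the invariant map of the Brauer group of $\Q_p$, up to sign. Let $h:\Spec A[1/p]\to\Spec B[1/p]$ be the finite \'etale cover, with $A$ as in \S\ref{s3}. Then $t\circ\Tr_h$ is non-zero on the class of the origin, so it is a non-zero multiple of $\tau_A$.

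By Theorem \ref{key}, the pairing defined by $t$ is thus an isomorphism for all constructible sheaves $h_*\cF'$ on $\Spec B[1/p]$. Every constructible sheaf is a quotient of one of these, and we conclude by d\'evissage.\qed

\subsection{Gluing formal neighbourhoods}
For $Y$ of finite type over $\Z$ and a constructible complex $\cG$ of $\L$-sheaves on $Y[1/p]$, put $\Phi_\cG(T)=R\Gamma(T[1/p],\cG)$ for $Y$-schemes $T$.

\begin{lem}\label{glue}
Let $W$ be an affine scheme of finite type over $\Z$, and write $\wh W_Z$ for the spectrum of its completion along a closed subset $Z$.
\begin{enumerate}
\item For $\cG$ on $W[1/p]$, the functor $Z\mapsto\Phi_\cG(\wh W_Z)$ has the Mayer--Vietoris property for $Z_1\cup Z_2$ and $Z_1\cap Z_2$.
\item Let $Y\to W$ be proper, let $Z'$ be the preimage of $Z$, and let $\cG$ be on $Y[1/p]$. Then $\Phi_\cG(Y\times_W\wh W_Z)\to\Phi_\cG(\wh Y_{Z'})$ is an isomorphism, for any finite affine covering of $Y$.
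\end{enumerate}
\end{lem}
\begin{proof}
Put $Y=W$ in (1). In both cases we have a cube $(T_J)$ of flat $Y$-schemes, and must show that the total complex of $\Phi_\cG(T_J)$ is acyclic. The cube has two properties.
\begin{enumerate}
\item[(a)] $L_{T_J/Y}\otimes^L\F_p=0$, since completions are flat and relatively perfect modulo $p$.
\item[(b)] The total complex of $R\Gamma(T_J,\mathscr M)$ is acyclic for every coherent $\cO_Y$-module $\mathscr M$. This follows from the Artin--Rees lemma in (1), and is the theorem on formal functions in (2).
\end{enumerate}
By colimits and finite cohomological dimension, (b) extends to all complexes with quasi-coherent cohomology.

Consider the triangle
\[R\Gamma(T_J,j_!\cG)\lra\Phi_\cG(T_J)\lra R\Gamma((T_J)_p,\Psi\cG).\]
By (E1), the first term is the cohomology of the closed subscheme along which we have completed. Its total complex is acyclic by Mayer--Vietoris for closed, resp.\ open, coverings.

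For the third term, resolve $\cG$ on the right by direct images of $\L$ from finite $Y$-schemes. Properties (a) and (b) pass to finite $Y$-schemes. So we may assume that $\cG=\L$ and that $Y$ is flat over $\Z$. By Galois descent, it suffices to prove acyclicity after base change to the ring of integers of $\C_p:=\wh{\ol\Q}_p$.

Let $(A_{\inf},\xi)$ be the corresponding perfect prism, and $\Delta_J$ the derived prismatic cohomology over it of the completed base change of $T_J$. By (E5) and \cite[Theorem 9.1]{BS}, the third term becomes the fibre of $\varphi-1$ on $\Delta_J[1/\xi]/p$. The complex $\Delta_J/p$ is derived $\xi$-complete. By the Hodge--Tate comparison \cite{BS} and (a), $\Delta_J/(p,\xi)$ has a functorial exhaustive increasing filtration with graded pieces
\[R\Gamma\bigl(T_J,\textstyle\bigwedge^qL_{Y/\Z}\otimes^L_\Z\cO_{\C_p}/p\bigr)[-q]\qquad(q\ge0),\]
up to twists. Their total complexes are acyclic by (b), and the lemma follows.
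\end{proof}

\subsection{Proof of Theorem \ref{formal}}
As before we may assume $\cL=i_*\cG$ or $\cL=j_!\cF$ with $\L$-sheaves $\cG$ and $\cF$. The first case follows from Proposition \ref{charp} and \eqref{jss} for $Z$.

For the second we allow any projective $\Z$-scheme $Y$, any closed $\iota:Z\to Y$, and any constructible complex $\cF$ of $\L$-sheaves on $Y[1/p]$. Put $D\cF=R\sHom(\cF,j^*\D_Y)$, which is constructible. By regular base change,
\[\Phi_{D\cF}(\wh W_J)=\RHom_{\wh W_J}(j_!\cF,j_!j^*\D_Y).\]
Apply $R\iota^!$, use (E2), and compose with $j_!j^*\D_Y\to\D_Y$. This gives a morphism
\[\Phi_{D\cF}(\wh Y_Z)\lra\RHom_Z(R\iota^!j_!\cF,\D_Z),\]
which is $\beta$ when $Y=P$. Let $K(Y,Z,\cF)$ be its cone. It has four properties.
\begin{enumerate}
\item[(a)] It vanishes for $Z=Y$ and for $Z=\emptyset$.
\item[(b)] It has the Mayer--Vietoris property in $Z$, by Lemma \ref{glue}\,(1).
\item[(c)] For $g:Y'\to Y$ projective, $K(Y',g^{-1}Z,\cF)=K(Y,Z,Rg_*\cF)$. For the targets this is adjunction. For the sources, use $Rg_*D=DRg_*$ and proper base change, and apply Lemma \ref{glue}\,(2) in each direction of the double \v Cech diagram of coverings of $Y$ and $Y'$. The case $g=\mathrm{id}$ shows that $K$ does not depend on the covering.
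\item[(d)] It vanishes for $Y=(\bP^1_\Z)^k$ and $Z=\{\infty\}^k$. Indeed, only one standard chart meets $Z$, and its completion is $\Spec\Z[[x_1,\dots,x_k]]$. So this is Theorem \ref{main}.
\end{enumerate}

Suppose first that $U=Y\ssm Z$ is affine. Complexes supported on $Z$ are handled by (c) and (a), so we may assume that $\cF$ is extended by zero from $U[1/p]$. Choose a closed immersion $(y_1,\dots,y_k):U\to\A^k_\Z$. By (c), we may replace $Y$ by the closure of the graph in $Y\times(\bP^1_\Z)^k$. Then $Z$ is the union of the sets $y_a^{-1}(\infty)$. By (b), it suffices to treat their intersections. Each of these is the preimage of $\{\infty\}^J$ under a map $Y\to(\bP^1_\Z)^J$, so (c) and (d) apply.

In general we use induction on the number of affine open sets needed to cover $Y\ssm Z$. Write $Z=Z_1\cap Z_2$, where $Y\ssm Z_1$ is affine and $Y\ssm Z_2$ needs fewer such sets. Since $Y$ is separated, $Y\ssm(Z_1\cup Z_2)$ also needs fewer. So (b) gives $K(Y,Z,\cF)=0$.\qed

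\subsection{Proof of Corollary \ref{hensel}}
Embedding a neighbourhood of $x$ in $P=\bP^r_\Z$, we may assume $X=P$. Let $R$ be the henselian local ring at $x$. Theorem \ref{formal} for $Z=\{x\}$ gives
\[\Ext^{1-m}_{\wh R}(\cL,\D)\cong H^m_x(X,\cL)^*.\]
By \cite{Po}, $\wh R$ is a filtered colimit of smooth $R$-algebras $R_\lambda$. Each has a point over the residue field, so there is a retraction $s_\lambda:R_\lambda\to R$. Both $\Ext^*(\cL,\D)$ and cohomology of $\D$ with supports over $x$ are functorial for these maps and commute with the colimit.

It follows that $\Ext^{1-m}_R(\cL,\D)\to\Ext^{1-m}_{\wh R}(\cL,\D)$ is injective. This is non-degeneracy on the right.

Conversely, let $0\ne\eta\in H^m_x(X,\cL)$. Choose $\xi\in\Ext^{1-m}_{\wh R}(\cL,\D)$ such that $c=\xi\circ\eta$ is non-zero in
\[H^1_x(\wh R,\D)=H^1_x(R,\D)=\Q/\Z.\]
For large $\lambda$, the class $\xi$ comes from a class $\xi_\lambda$ over $R_\lambda$, and $\xi_\lambda\circ\eta=c$ holds over $R_\lambda$ with supports over $x$. Applying $s_\lambda$ gives a class over $R$ whose product with $\eta$ is $c\ne0$.\qed

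\providecommand{\C}{\mathbb C}
\end{document}
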